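\documentclass[12pt,reqno]{amsart}
\usepackage{amsfonts,amssymb}
\usepackage[colorlinks=true]{hyperref}
\usepackage[margin=3cm,a4paper]{geometry}

\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\les}{\lesssim}
\newcommand{\ges}{\gtrsim}
\newcommand{\e}{\varepsilon}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\dv}{\operatorname{div}}
\def\norm#1{\|#1\|}
\def\jb#1{\langle#1\rangle}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\begin{document}

\title[Fractional Schr\"odinger equation without symmetry]{On sharp well-posedness and scattering for the fractional Schr\"odinger equation without radial symmetry}
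\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider $i\partial_tu=(-\Delta)^{a/2}u\pm|u|^{p-1}u$ in $\R^d$, $1<a<2$, for data with no symmetry or angular regularity. We prove well-posedness in $H^s$, $s<1$, when $s$ exceeds
\[\max\Big\{\frac d2-\frac a{p-1},\ \frac{d(2-a)}4,\ \frac d2-\frac a{4-2a}\Big\},\]
and we show that the Picard iteration fails below this exponent. In particular, the energy-subcritical and energy-critical problems are well-posed in the energy space, in every dimension $d\ge2$, if $(d-a)(2-a)<a$. For the defocusing equation in $d\geq3$, we prove that all solutions in the energy space scatter if $\max\{1+\frac4d,5-2a\}<p<\frac{d+a}{d-a}$. The main tool is a weighted $L^2_{t,x}$ estimate without loss of derivatives, which replaces the false $L_t^2L_x^\infty$ Strichartz estimate.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

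This paper is about the Cauchy problem for the fractional Schr\"odinger equation
\begin{align}\label{eq:nls}
i\partial_tu=D^au+\mu|u|^{p-1}u,\quad u(0,x)=\phi(x),
\end{align}
where $u:\R\times\R^d\to\C$, $D=\sqrt{-\Delta}$, $p>1$ and $\mu=\pm1$. Throughout, $d\geq2$ and $1<a<2$, the range that occurs in Laskin's fractional quantum mechanics \cite{Laskin}. The mass $\norm{u}_2^2$ and the energy
\[\frac12\norm{D^{a/2}u}_2^2+\frac\mu{p+1}\norm{u}_{p+1}^{p+1}\]
are formally conserved. Thus the energy space is $H^{a/2}$, the sign $\mu=1$ is defocusing, and the power $p=\frac{d+a}{d-a}$ is energy-critical.

Let $S(t)=e^{-itD^a}$. The Strichartz estimates (see \cite{KT,HS}) read
\begin{align}\label{eq:str}
\norm{S(t)f}_{L_t^qL_x^r}\les\norm{f}_{\dot H^{\frac d2-\frac dr-\frac aq}},\quad \frac2q+\frac dr\leq\frac d2,\quad q\geq 2,\ 2\leq r<\infty.
\end{align}
Since $a<2$, they lose derivatives unless $(q,r)=(\infty,2)$. For general data the usual remedy is to place the potential $|u|^{p-1}$ in $L_t^1L_x^\infty$. In this way Hong and Sire \cite{HS} and Dinh \cite{Dinh} obtained local well-posedness for
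\begin{align}\label{eq:old}
s>\frac d2-\frac a{\max\{p-1,2\}},
\end{align}
and at the scaling regularity when $p>3$, provided the nonlinearity is smooth enough. The method stops at the cubic power: Guo, Li, Nakanishi and Yan \cite{GLNY} proved that the estimate
\begin{align}\label{eq:false}
\norm{S(t)g}_{L_t^2L_x^\infty}\les\norm{g}_{H^{\frac{d-a}2}}
\end{align}
is false (see also \cite{CGZ} for related counterexamples). They recovered it after averaging on spheres, and applied this to the critical cubic equation in the plane for data with one angular derivative.

Condition \eqref{eq:old} allows the energy space only if $a>d/2$, which is never the case for $d\geq4$. For this reason most of the global theory assumes radial symmetry, under which there are Strichartz estimates without loss for $a>\frac{2d}{2d-1}$ \cite{GW}. See \cite{GSWZ} for the radial energy-critical problem and \cite{SWYZ} for radial scattering in the subcritical case.

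Our aim is to find out how much of this theory holds for general data. The answer involves three exponents:
\begin{align*}
s_c=\frac d2-\frac a{p-1},\qquad s_g=\frac{d(2-a)}4,\qquad s_\ell=\frac d2-\frac a{4-2a}.
\end{align*}
The first comes from scaling, and the second from a single wave packet (compare \cite{CHKL} for $d=1$). The third seems to be new. It comes from a slow wave that focuses along the path of a much faster packet. The space $X^s$ below is defined at the end of this section.

\begin{thm}\label{thm1}
Assume $s<1$ and
\begin{align}\label{eq:cond}
s\geq s_c,\quad s\geq s_g,\quad s>s_\ell.
\end{align}

(1) For each $\phi\in H^s$ there is $T>0$ such that \eqref{eq:nls} has a unique solution in $C([-T,T];H^s)\cap X^s([-T,T])$. On a neighborhood of $\phi$ in $H^s$ the solution map is continuous in $H^s$ and Lipschitz in $L^2$. If the three inequalities in \eqref{eq:cond} are strict, then $T$ depends only on $\norm{\phi}_{H^s}$.

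(2) If $s=s_c$ and $\norm{\phi}_{\dot H^{s_c}}$ is small, then the solution is global and scatters: there are $\phi_\pm\in H^s$ with $\norm{u(t)-S(t)\phi_\pm}_{H^s}\to0$ as $t\to\pm\infty$.
\end{thm}

Thus the scaling regularity is reached as soon as $p\geq1+\frac4d$ and $p>5-2a$, provided $s_c<1$. This includes the cubic equation in $d=2,3$, with no angular regularity.

None of the three exponents can be lowered by an iteration argument. Any such argument bounds the first Picard iterate:
\begin{align}\label{eq:picard}
\sup_{0\leq t\leq T}\norm{\cI(\phi)(t)}_{H^s}\les\norm{\phi}_{H^s}^p,\qquad \cI(\phi)(t)=\int_0^tS(t-\tau)\big(|S(\tau)\phi|^{p-1}S(\tau)\phi\big)d\tau.
\end{align}

\begin{thm}\label{thm2}
Let $0<T<\infty$. The estimate \eqref{eq:picard} holds under the assumptions of Theorem \ref{thm1}. It fails if $0\leq s<\max\{s_c,s_g,s_\ell\}$.
\end{thm}

The case $s=a/2$ gives the threshold for the energy space. Let
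\[a_d=\frac{d+3-\sqrt{d^2-2d+9}}2\]
be the root of $(d-a)(2-a)=a$ in $[1,2)$. For example $a_2=1$ and $a_3=3-\sqrt3$.

\begin{cor}\label{cor}
Let $a>a_d$ and $1<p\leq\frac{d+a}{d-a}$. Then \eqref{eq:nls} is locally well-posed in $H^{a/2}$, and mass and energy are conserved. If $p<\frac{d+a}{d-a}$ and $\mu=1$, all solutions are global. If $p=\frac{d+a}{d-a}$, solutions with $\norm{\phi}_{\dot H^{a/2}}$ small are global and scatter. On the other hand, if $a<a_d$, then \eqref{eq:picard} fails in $H^{a/2}$ for every $p>1$.
\end{cor}

Next we turn to large data. For $a=2$, scattering in the energy space for the defocusing equation is the classical theorem of Ginibre and Velo \cite{GV}. We are not aware of an earlier result of this kind for $1<a<2$ without symmetry, for any power $p$.

\begin{thm}\label{thm3}
Let $d\geq3$, $\mu=1$ and
\begin{align}\label{eq:prange}
\max\Big\{1+\frac4d,\ 5-2a\Big\}<p<\frac{d+a}{d-a}.
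\end{align}
Then for every $\phi\in H^{a/2}$ the solution of \eqref{eq:nls} is global, and there are $\phi_\pm\in H^{a/2}$ such that $\norm{u(t)-S(t)\phi_\pm}_{H^{a/2}}\to0$ as $t\to\pm\infty$.
\end{thm}

The range \eqref{eq:prange} is nonempty exactly when $a>a_d$. The positive results above rest on the following estimate, which we prove in a form that applies to nonlinear solutions (Proposition \ref{prop:w}).

\begin{thm}\label{thm4}
If $m\geq\frac4d$ and $m>4-2a$, then
\begin{align*}
\int_{\R^{1+d}}|S(t)g|^m|S(t)f|^2\,dxdt\les\norm{g}_{\dot H^{\frac d2-\frac am}}^m\norm{f}_{L^2}^2.
\end{align*}
\end{thm}

For $m=2$ this is what the homogeneous version of \eqref{eq:false} would have given. The new point is that $m$ may be smaller than $2$. To prove it we cut the high frequency wave into frequency cubes, as in \cite{KlT}. For each cube we foliate space-time by hyperplanes that move at almost the group velocity of that cube, and apply Strichartz estimates to both waves across this foliation. The high frequency wave loses a power of the frequency, and the low frequency wave gains one because it crosses the hyperplanes quickly. The gain wins exactly when $m>4-2a$. Lateral space-time norms, also in moving frames, were developed for Schr\"odinger maps in \cite{IK,BIKT}.

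The contraction in a weak metric used for Theorem \ref{thm1} goes back to Kato \cite{Kato}. For Theorem \ref{thm3} we prove a substitute for the interaction Morawetz estimate of \cite{CKSTT}. It uses only the convexity of $|\xi|^a$, together with the averaging over scales of Dodson and Murphy \cite{DM}. The passage from this estimate to decay follows the scheme of Lin and Strauss \cite{LS}.

\begin{rem}
We do not treat the endpoint $s=s_\ell$, the range $s\geq1$, or large data for the energy-critical power. The restriction $s<1$ comes from using only first differences of the nonlinearity. It excludes no threshold when $d\leq3$ and $p\leq3$, and it never excludes the energy space. Theorem \ref{thm2} concerns the iteration; it does not say that solutions fail to exist.
\end{rem}

\medskip

\noindent{\bf Notations.}
We write $F(u)=\mu|u|^{p-1}u$, $\delta_hu=u(\cdot+h)-u$ for $h\in\R^d$, and $\cD G(t)=\int_{t_0}^tS(t-\tau)G(\tau)d\tau$, where $t_0$ is the initial time. For $N\in2^\Z$, $P_N$ and $P_{\leq N}$ are the usual Littlewood--Paley operators, with symbols taking values in $[0,1]$, and $u_N=P_Nu$.

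For an interval $I$, $V^2=V^2(I)$ is the space of right-continuous $u:I\to L^2$ for which
\[\norm{u}_{V^2}=\sup_{t}\norm{u(t)}_2+\sup_{t_0<\dots<t_J}\Big(\sum_j\norm{S(-t_j)u(t_j)-S(-t_{j-1})u(t_{j-1})}_2^2\Big)^{1/2}\]
is finite. We set
\[\norm{u}_{X^s(I)}^2=\sum_N\jb{N}^{2s}\norm{u_N}_{V^2}^2,\qquad X=X^0\subset V^2.\]
A \emph{$q$-atom} is a function $\sum_j1_{I_j}(t)S(t)f_j$ with finitely many disjoint intervals $I_j=[t_{j-1},t_j)$ and $\sum_j\norm{f_j}_2^q\leq1$. We use the embedding $V^2\subset U^q$ of \cite{KoT,HHK}: if $q>2$, every $u\in V^2$ is a sum $\sum_nc_nu^{(n)}$ of $q$-atoms with $\sum|c_n|\les\norm{u}_{V^2}$. After projecting, the atoms have the same frequency support as $u$. In particular \eqref{eq:str} gives
\begin{align}\label{eq:strV}
\norm{u_N}_{L^q_{t,x}}\les N^{\frac d2-\frac{d+a}q}\norm{u_N}_{V^2},\quad 2+\tfrac4d\leq q<\infty.
\end{align}
For a weight $V\geq0$ on $I\times\R^d$ we define
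\[K_I(V)=\sup_{\norm{w}_{X(I)}\leq1}\int_I\int_{\R^d}V|w|^2\,dxdt.\]
This quantity is monotone, subadditive and invariant under spatial translations of $V$. Also $K_I(1)\les|I|$.

\section{A weighted $L^2_{t,x}$ estimate without loss of derivatives}

The goal of this section is the following proposition, which contains Theorem \ref{thm4}. Put $s(m)=\frac d2-\frac am$.

\begin{prop}\label{prop:w}
Let $m\geq\frac4d$ and $m>4-2a$. Then, uniformly in $I$ and $u\in X(I)$,
\begin{align}\label{eq:w}
K_I(|u|^m)\les\Big(\sup_\lambda\lambda^{s(m)}\norm{u_\lambda}_{V^2}\Big)^m.
\end{align}
\end{prop}

We begin with Strichartz estimates across moving hyperplanes. For a speed $c\in\R$ and $y=(y_1,y')\in\R\times\R^{d-1}$, write
\[\norm{u}_{q,r}=\norm{u(t,y+cte_1)}_{L^q_{y_1}L^r_{t,y'}}.\]

\begin{lem}\label{lem:lat}
Let $\chi$ be a real function supported in a ball $B$, with $|\chi|\leq1$, and let $\nu,\ell>0$. Assume that $|\partial_1|\xi|^a-c|\sim\nu$ on $B$, and that
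\begin{align}\label{eq:ker}
\Big|\int e^{iy\cdot\xi-it(|\xi|^a-c\xi_1)}\chi(\xi)^2d\xi\Big|\les\jb{y_1/\ell}^{-d/2}\quad\text{for all } t,y.
\end{align}
If $2<q<\infty$ and $\frac2q+\frac dr\leq\frac d2$, then
\[\norm{S(t)\chi(-i\nabla)f}_{q,r}\les\nu^{-1/r}\ell^{1/q}\norm{f}_2.\]
\end{lem}
\begin{proof}
Let $A(y_1)f$ be the function $(t,y')\mapsto [S(t)\chi(-i\nabla)f](y+cte_1)$. The map $\xi\mapsto(|\xi|^a-c\xi_1,\xi')$ is injective on $B$ with Jacobian $\sim\nu$. So Plancherel's theorem gives $\norm{A(y_1)}_{L^2\to L^2}\les\nu^{-1/2}$. The operator $A(y_1)A(z_1)^*$ is a convolution in $(t,y')$, whose kernel is a constant multiple of the integral in \eqref{eq:ker} evaluated at $y_1-z_1$. By interpolation,
\[\norm{A(y_1)A(z_1)^*}_{L^{r'}\to L^r}\les\nu^{-2/r}\jb{(y_1-z_1)/\ell}^{-d(\frac12-\frac1r)}\les\nu^{-2/r}\ell^{2/q}|y_1-z_1|^{-2/q}.\]
The Hardy--Littlewood--Sobolev inequality and duality finish the proof.
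\end{proof}

Let $[N,\lambda]=\max\{N/\lambda,\lambda/N\}$.

\begin{lem}\label{lem:dy}
Let $m$ be as in Proposition \ref{prop:w}. There is $\delta>0$ such that
\[\int_I\int|u_\lambda|^m|w_N|^2\,dxdt\les[N,\lambda]^{-2\delta}\big(\lambda^{s(m)}\norm{u_\lambda}_{V^2}\big)^m\norm{w_N}_{V^2}^2.\]
\end{lem}
\begin{proof}
By scaling we take $\lambda=1$. We drop the subscripts and normalize $\norm{u}_{V^2}=\norm{w}_{V^2}=1$. Since $\norm{u}_{L^\infty_{t,x}}\les1$ and $m=2$ satisfies the hypotheses, we may assume $m\leq2$.

{\bf Case 1:} $N\les1$.

H\"older's inequality and \eqref{eq:strV} with $q=m+2$ give the bound $N^{d-\frac{2(d+a)}{m+2}}$. The exponent is positive because $md\geq4>2a$.

{\bf Case 2:} $N\gg1$.

Write $w=\sum_Qw_Q$, where $\widehat{w_Q}=1_Q\widehat w$ and $Q$ runs over $O(N^d)$ unit cubes of a lattice. We first claim that, with $\varphi(x)=\jb{x}^{-d-1}$,
\begin{align}\label{eq:orth}
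\int|u|^m|w|^2dx\les\sum_Q\int(\varphi*|u|^m)|w_Q|^2dx
\end{align}
at each time. For large $M$ let $u^*(z)=\sup_x|u(x)|\jb{x-z}^{-M}$, which is finite. Since $u$ equals its convolution with a fixed Schwartz function, $u^*\les|u|*\jb{\cdot}^{-M}$. It follows that $(u^*)^m\les\varphi*|u|^m$. For $m\geq1$ this is H\"older's inequality. For $m<1$ we bound $|u(x)|^{1-m}$ by $(u^*(z)\jb{x-z}^M)^{1-m}$ in the convolution and divide by $u^*(z)^{1-m}$. Now take a Schwartz function $\eta$ with compact Fourier support and $|\eta|\geq1$ on the unit ball. By Plancherel's theorem,
\[\int_{|x-z|\leq1}|w|^2dx\les\sum_Q\int|\eta(x-z)|^2|w_Q(x)|^2dx.\]
Multiplying by $u^*(z)^m$ and integrating in $z$ proves \eqref{eq:orth}.

Next we choose exponents. Let $\tilde r>2$ be close to $2$, and define $\tilde q,q,r$ by
\[\frac2{\tilde q}+\frac d{\tilde r}=\frac d2,\qquad\frac2q+\frac m{\tilde q}=1,\qquad\frac2r+\frac m{\tilde r}=1.\]
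Then $2<\tilde r<\tilde q<\infty$ and $2<q<r<\infty$. Moreover
\[\frac2q+\frac dr=1+\frac d2-\frac{md}4\leq\frac d2.\]
As $\tilde r\to2$ we have $\tilde q\to\infty$, $q\to2$ and $\frac2r\to1-\frac m2$.

Fix $Q$ and rotate the coordinates so that its center is $\rho e_1$, $\rho\sim N$. Let $T=N^{2-a}$. Take a bump function $\chi$ equal to $1$ on $Q$ and supported in the ball $B=B(\rho e_1,d)$. On $B$ the Hessian of $|\xi|^a$ is comparable to $T^{-1}$ times the identity, and the higher derivatives are $O(T^{-1})$. Hence, for a large constant $C_1$, the speed
\[c=a\rho^{a-1}-C_1T^{-1}\sim N^{a-1}\]
satisfies $\partial_1|\xi|^a-c\sim T^{-1}$ on $B$. We apply Lemma \ref{lem:lat} twice with this $c$.

$\bullet$ For the high frequency wave, the integral in \eqref{eq:ker} is $O(\jb{t/T}^{-d/2})$ by stationary phase. It is $O(\jb{y_1}^{-d})$ when $|y_1|\gg|t|/T$, by integration by parts in $\xi_1$. So the lemma applies with $\nu=T^{-1}$ and $\ell=1$:
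\begin{align}\label{eq:hi}
\norm{S(t)f_Q}_{q,r}\les T^{1/r}\norm{f_Q}_2.
\end{align}

$\bullet$ For the low frequency wave, take $\chi$ to be a bump function on an annulus $|\xi|\sim1$. As $c\gg1$, we have $|\partial_1|\xi|^a-c|\sim c$ on a ball containing its support. The integral in \eqref{eq:ker} is $O((1+|t|+|x|)^{-d/2})$ with $x=y+cte_1$, and $|y_1|\les c(|t|+|x|)$. So the lemma applies with $\nu=\ell=c$:
\[\norm{S(t)g_1}_{\tilde q,\tilde r}\les c^{\frac1{\tilde q}-\frac1{\tilde r}}\norm{g_1}_2.\]
Since $\tilde r<\tilde q$, Minkowski's inequality extends this bound to $\tilde r$-atoms. As $\tilde r>2$, we conclude that
\begin{align}\label{eq:lo}
\norm{u}_{\tilde q,\tilde r}\les c^{\frac1{\tilde q}-\frac1{\tilde r}}.
\end{align}
The same bound holds for every spatial translate of $u$.

The square root of the integral to be estimated is a seminorm in $w$. So we may assume that $w=\sum_j1_{I_j}S(t)f_j$ is a $q$-atom. Since $q<r$, \eqref{eq:hi} gives $\norm{w_Q}_{q,r}^q\les T^{q/r}\sum_j\norm{f_{j,Q}}_2^q$. By H\"older's inequality in $Q$,
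\[\sum_Q\Big(\sum_j\norm{f_{j,Q}}_2^q\Big)^{2/q}\les N^{d(1-\frac2q)}\Big(\sum_j\sum_Q\norm{f_{j,Q}}_2^q\Big)^{2/q}\les N^{d(1-\frac2q)}.\]
Now use \eqref{eq:orth}, and for each $Q$ apply H\"older's inequality in the frame attached to $Q$, together with \eqref{eq:lo}. This gives
\[\int_I\int|u|^m|w|^2\les N^{(a-1)m(\frac1{\tilde q}-\frac1{\tilde r})+(2-a)\frac2r+d(1-\frac2q)}.\]
As $\tilde r\to2$ the exponent tends to
\[-(a-1)\frac m2+(2-a)\Big(1-\frac m2\Big)=2-a-\frac m2<0.\]
It remains to fix $\tilde r$ close enough to $2$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:w}]
Normalize the right side of \eqref{eq:w} to be $1$. For each $N$ we have the pointwise bound $|u|^m\les\sum_\lambda[N,\lambda]^{\delta/4}|u_\lambda|^m$. By the Cauchy--Schwarz inequality and Lemma \ref{lem:dy},
\begin{align*}
\int_I\int|u|^m|w_N||w_{N'}|&\les\sum_\lambda[N,\lambda]^{-3\delta/4}[N',\lambda]^{-\delta}\norm{w_N}_{V^2}\norm{w_{N'}}_{V^2}\\
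&\les[N,N']^{-\delta/2}\norm{w_N}_{V^2}\norm{w_{N'}}_{V^2}.
\end{align*}
Summing over $N$ and $N'$ by Schur's test gives \eqref{eq:w}.
\end{proof}

\section{Well-posedness above the threshold}

Here we prove Theorem \ref{thm1} and the positive part of Theorem \ref{thm2}. The weighted estimate controls the Duhamel integral as follows.

\begin{lem}\label{lem:duh}
Suppose $|G|\leq V|w|$, with $w\in X(I)$ and $K_I(V)<\infty$. Then $\cD G\in C(I;L^2)$ and $\norm{\cD G}_X\les K_I(V)\norm{w}_X$.
\end{lem}
\begin{proof}
For $v\in X$ and any subinterval $J$,
\[\int_J\int|G||v|\leq K_I(V)^{1/2}\norm{V^{1/2}w}_{L^2(J\times\R^d)}\norm{v}_X\leq K_I(V)\norm{w}_X\norm{v}_X.\]
Taking $v=S(t)f$ defines $\int_JS(-t)G\,dt$ as an element of $L^2$, and shows that it tends to $0$ with $|J|$. By duality, $\norm{\cD G}_X$ is bounded by a constant times the supremum of $|\int_I\int G\bar v|$ over $v=\sum_Nc_NP_Nv^{(N)}$, where the $v^{(N)}$ are $2$-atoms and $\sum c_N^2\leq1$. Such $v$ satisfy $\norm{v}_X\les1$.
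\end{proof}

Recall that $|F(u)-F(v)|\les(|u|^{p-1}+|v|^{p-1})|u-v|$. By Lemma \ref{lem:duh} and translation invariance, there is $\e_0>0$ with the following property. If $u,v\in X$ and $K_I(|u|^{p-1}),K_I(|v|^{p-1})\leq\e_0$, then
\begin{align}\label{eq:con}
\norm{\cD F(u)-\cD F(v)}_X\leq\tfrac14\norm{u-v}_X,\qquad\norm{\delta_h\cD F(u)}_X\leq\tfrac14\norm{\delta_hu}_X.
\end{align}

\begin{proof}[Proof of Theorem \ref{thm1}]
Note that $s\geq s_g>0$. Define $m$ by $s=s(m)$. Then \eqref{eq:cond} says exactly that
\[m\geq p-1,\quad m\geq\frac4d,\quad m>4-2a.\]
Choose $C_0$ with $\norm{S(t)f}_X\leq C_0\norm{f}_2$. Let $\cB(\phi)$ be the set of $u\in C(I;L^2)\cap X(I)$ such that
\[\norm{u}_X\leq2C_0\norm{\phi}_2,\qquad\norm{\delta_hu}_X\leq2C_0\norm{\delta_h\phi}_2\quad\text{for all }h\in\R^d.\]
It is complete in the metric of $X$. The multiplier $N^d\int_{|h|\leq1/N}(1-e^{ih\cdot\xi})dh$ is comparable to $1$ on $|\xi|\sim N$. Hence every $u\in\cB(\phi)$ satisfies
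\begin{align}\label{eq:env}
\norm{u_N}_{V^2}\les\sup_{|h|\leq1/N}\norm{\delta_hu}_X\les\omega_\phi(N):=\big\|\min\{1,|\xi|/N\}\,\widehat\phi\,\big\|_2.
\end{align}
Since $0<s<1$, we have $\sum_NN^{2s}\omega_\phi(N)^2\sim\norm{\phi}_{\dot H^s}^2$. Therefore
\begin{align}\label{eq:Xs}
\cB(\phi)\subset C(I;H^s),\qquad\norm{u}_{X^s}\les\norm{\phi}_{H^s}\quad\text{for }u\in\cB(\phi).
\end{align}

For dyadic $L$, split $u=P_{\leq L}u+u_{>L}$. We apply Bernstein's inequality to the first term. For the second we use $|u_{>L}|^{p-1}\leq1+|u_{>L}|^m$ and Proposition \ref{prop:w}. The result is
\begin{align}\label{eq:small}
K_I(|u|^{p-1})\les|I|\big(1+L^{d/2}\norm{u}_X\big)^{p-1}+\sup_{N\geq L}\big(N^s\norm{u_N}_{V^2}\big)^m.
\end{align}
By \eqref{eq:env} we can choose first $L$ and then $I=[-T,T]$ so that $K_I(|u|^{p-1})\leq\e_0$ for all $u\in\cB(\phi)$. By \eqref{eq:con}, the map $u\mapsto S(t)\phi-i\cD F(u)$ is then a contraction on $\cB(\phi)$, and its fixed point is a solution.

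The same $L$ and $T$ can be used for all data $\psi$ near $\phi$ in $H^s$, because $N^s\omega_\psi(N)\leq N^s\omega_\phi(N)+C\norm{\phi-\psi}_{H^s}$. The corresponding solutions satisfy $\norm{u-v}_X\leq2C_0\norm{\phi-\psi}_2$ by \eqref{eq:con}. For a convergent sequence of data in $H^s$, \eqref{eq:env} makes the high frequency tails uniformly small in $X^s$. This gives continuity in $H^s$.

For any $u\in X^s(I)$, \eqref{eq:small} shows that $K_J(|u|^{p-1})\leq\e_0$ on all sufficiently short $J\subset I$. So uniqueness follows from \eqref{eq:con}. If the inequalities in \eqref{eq:cond} are strict, we use \eqref{eq:small} with some $s'<s$ that still satisfies them. Since $N^{s'}\omega_\phi(N)\les N^{s'-s}\norm{\phi}_{H^s}$, the time $T$ then depends only on $\norm{\phi}_{H^s}$. This proves (1).

If $s=s_c$, then $m=p-1$. Proposition \ref{prop:w} and \eqref{eq:env} give
\[K_\R(|u|^{p-1})\les\norm{\phi}_{\dot H^s}^{p-1}\quad\text{for }u\in\cB(\phi).\]
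So for small data the contraction works on $I=\R$. By \eqref{eq:Xs}, $S(-t)u(t)$ has finite $2$-variation in $H^s$, and therefore it converges as $t\to\pm\infty$. This proves (2).
\end{proof}

\begin{rem}\label{rem:H1}
If in addition $\phi\in H^1$, then $\norm{\delta_hu}_X\les|h|\norm{\nabla\phi}_2$. So the solution is bounded in $H^1$ on each compact interval of existence.
\end{rem}

To obtain \eqref{eq:picard}, normalize $\norm{\phi}_{H^s}=1$ and let $u=S(t)\phi$. Then $K_{[0,T]}(|u|^{p-1})\les1$ by \eqref{eq:small}. By Lemma \ref{lem:duh}, a fixed multiple of $\cI(\phi)$ lies in $\cB(\phi)$, and \eqref{eq:Xs} applies.

\section{The iteration fails below the threshold}

We now prove the negative part of Theorem \ref{thm2}. Suppose that \eqref{eq:picard} holds for some $s\geq0$. Let $\widehat f,\widehat g$ be bounded and compactly supported, with $\widehat f$ supported in $|\xi|\sim N\geq1$. Normalize $\norm{f}_{H^s}=\norm{g}_{H^s}=1$. For $z,w\in\C$ we have the monotonicity inequality
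\[\re\Big[\big(|z+w|^{p-1}(z+w)-|z-w|^{p-1}(z-w)\big)\bar w\Big]\ges|z|^{p-1}|w|^2.\]
Therefore
\begin{align*}
\int_0^T\int|S(t)g|^{p-1}|S(t)f|^2&\les\big|\jb{\cI(g+f)(T)-\cI(g-f)(T),\,S(T)f}\big|\\
&\les\norm{f}_{H^{-s}}\sim\norm{f}_2^2.
\end{align*}
By homogeneity, without any normalization,
\begin{align}\label{eq:nec}
\int_0^T\int|S(t)g|^{p-1}|S(t)f|^2\les\norm{g}_{H^s}^{p-1}\norm{f}_2^2.
\end{align}

Let $N$ be large and $N^{(2-a)/2}\leq\lambda\leq N$. Let $\widehat f$ be the characteristic function of $B(Ne_1,\lambda/4)$. For a small fixed $\e$, put
\[c=aN^{a-1},\quad\tau=\e\lambda^{-2}N^{2-a},\quad\mathcal T=\{0\leq t\leq\tau,\ |x-cte_1|\leq\e/\lambda\}.\]
Then $\tau\leq T$. Taylor expansion of $|\xi|^a$ at $Ne_1$ shows that $|S(t)f|\ges\lambda^d$ on $\mathcal T$. Hence $\int_{\mathcal T}|S(t)f|^2\ges\tau\norm{f}_2^2$, and \eqref{eq:nec} implies
\begin{align}\label{eq:tube}
\tau^{\frac1{p-1}}\inf_{\mathcal T}|S(t)g|\les\norm{g}_{H^s}.
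\end{align}
We test this in three ways and let $N\to\infty$.

$\bullet$ Take $\lambda=N$ and $g=f$. Then $N^{d-\frac a{p-1}}\les N^{s+\frac d2}$, so $s\geq s_c$.

$\bullet$ Take $\lambda=N^{(2-a)/2}$ and $g=f$. Then $\tau\sim1$ and $\lambda^d\les N^s\lambda^{d/2}$, so $s\geq s_g$.

$\bullet$ Take $\lambda=N^{(2-a)/2}$ again, and let $\widehat g$ be the characteristic function of
\[E=\big\{\xi\in[-\lambda,\lambda]^d:\ \big|c\xi_1-|\xi|^a\big|\leq1\big\}.\]
Since $c\gg\lambda^{a-1}$, the function $c\xi_1-|\xi|^a$ has derivative $\sim c$ in $\xi_1$ on the cube. For each $\xi'$ it vanishes at a point with $|\xi_1|\ll\lambda$. Thus $|E|\sim\lambda^{d-1}/c$. For $(t,x)\in\mathcal T$ and $\xi\in E$,
\[x\cdot\xi-t|\xi|^a=(x-cte_1)\cdot\xi+t(c\xi_1-|\xi|^a)=O(\e).\]
So $|S(t)g|\ges|E|$ on $\mathcal T$, while $\norm{g}_{H^s}\les\lambda^s|E|^{1/2}$. Now \eqref{eq:tube} gives $\lambda^{d-1-2s}\les c\sim\lambda^{\frac{2(a-1)}{2-a}}$, that is,
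\[s\geq\frac{d-1}2-\frac{a-1}{2-a}=s_\ell.\]
This completes the proof of Theorem \ref{thm2}.

\begin{proof}[Proof of Corollary \ref{cor}]
The inequality $s_\ell<a/2$ is equivalent to $(d-a)(2-a)<a$, that is, to $a>a_d$. It implies $d(2-a)<a(3-a)<2a$, and so $s_g<a/2$. Finally, $s_c\leq a/2$ is equivalent to $p\leq\frac{d+a}{d-a}$. Apply Theorems \ref{thm1} and \ref{thm2} with $s=a/2$. The conservation laws are proved in the appendix. For $\mu=1$ they bound the $H^{a/2}$ norm, which controls the existence time when $p<\frac{d+a}{d-a}$.
\end{proof}

\section{Scattering for large data}

This section contains the proof of Theorem \ref{thm3}. Assumption \eqref{eq:prange} says that $\max\{s_g,s_\ell\}<s_c<a/2$. So Corollary \ref{cor} provides a global solution $u$ that is bounded in $H^{a/2}$. From now on implicit constants may depend on this bound. By time reversal it is enough to consider $t\to+\infty$.

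We first show that $u$ is rarely concentrated.

\begin{lem}\label{lem:mor}
For $R_0\geq1$, $T>0$ and every integer $J\geq1$,
\begin{align}\label{eq:mor}
\frac1T\int_0^T\iint_{|x-y|\leq R_0}|u(t,x)|^{p+1}|u(t,y)|^2\,dxdydt\les\frac1J+\frac{2^JR_0}T.
\end{align}
\end{lem}
\begin{proof}
By continuous dependence and Remark \ref{rem:H1} we may assume that $u$ is bounded in $H^1$ on $[0,T]$. The constants will not depend on this. Note also that $F(u)\in L^2([0,T]\times\R^d)$. This follows from \eqref{eq:strV} with $q=2p$, because $0<\frac d2-\frac{d+a}{2p}<\frac a2$.

The function $U(t,x,y)=u(t,x)u(t,y)$ solves
\[i\partial_tU=(H+W)U,\quad H=D_x^a+D_y^a,\quad W=|u(t,x)|^{p-1}+|u(t,y)|^{p-1}.\]
Let $v(\xi)=a|\xi|^{a-2}\xi$. Let $\Pi$ and $\cV$ be the Fourier multipliers on $\R^{2d}$ with the vector symbols $\xi-\xi'$ and $v(\xi)-v(\xi')$, where $(\xi,\xi')$ is dual to $(x,y)$. With $\varsigma=1-\frac a2\in(0,\frac12)$, the $H^{a/2}$ bound gives
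\begin{align}\label{eq:U}
\norm{U}_{H^{1/2}}+\norm{\cV U}_{H^\varsigma}+\norm{\Pi U}_{H^{-\varsigma}}\les1.
\end{align}
A function $g$ on $\R^d$ will act on $\R^{2d}$ as multiplication by $g(x-y)$.

Let $b\in C_0^\infty(\R^d;\R^d)$ be odd, and set $M(t)=\re\jb{b\cdot\Pi U,U}$. Then $|M|\les\norm{b}_{W^{1,\infty}}$ by \eqref{eq:U}, and
\begin{align}\label{eq:Mprime}
M'=\re\sum_k\jb{i[H,b_k]U,\Pi_kU}+\frac{2(p-1)}{p+1}\iint(\dv b)(x-y)|u(x)|^{p+1}|u(y)|^2.
\end{align}
Indeed, the potential contributes $\iint W\{b\cdot(\nabla_x-\nabla_y)|U|^2+2(\dv b)|U|^2\}$, and an integration by parts gives the last term. The identity is justified by mollifying $U$, since $\nabla U$ and $WU$ are in $L^2_{t,x,y}$ and, as we are about to see, the first term is continuous on $H^{a/2}$.

Since $1<a<2$, we have
\[|v(\xi+\eta)-v(\xi)|\les|\eta|^{a-1},\qquad\big||\xi+\eta|^a-|\xi|^a-v(\xi)\cdot\eta\big|\les|\eta|^a.\]
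Writing $g$ as a Fourier integral, we deduce the following bounds for operator norms on $H^\varsigma$:
\begin{align}\label{eq:comm}
\norm{i[H,g]-\nabla g\cdot\cV}\les\int|\eta|^a\jb{\eta}|\widehat g|\,d\eta,\qquad\norm{[\cV,g]}\les\int|\eta|^{a-1}\jb{\eta}|\widehat g|\,d\eta.
\end{align}

Let $\chi$ be a real radial bump function, equal to $1$ on $|x|\leq1$ and supported in $|x|\leq2$. For $R\geq1$ put $\chi_R=\chi(\cdot/R)$ and $b_R=x\chi_R^2$. The Jacobian matrix of $b_R$ is $\chi_R^2\,\mathrm{Id}+G_R$, where $G_R$ is supported in $R\leq|x|\leq2R$ and $\norm{G_R}_{W^{1,\infty}}\les1$. By \eqref{eq:U}, \eqref{eq:comm} and $[\Pi,\chi_R]=O(R^{-1})$, the first term of \eqref{eq:Mprime} with $b=b_R$ equals
\[\jb{\cV\chi_RU,\Pi\chi_RU}+\re\jb{G_R\cV U,\Pi U}+O(R^{1-a}).\]
The first term here is nonnegative, because $(v(\xi)-v(\xi'))\cdot(\xi-\xi')\geq0$ by convexity.

Now take $b=\frac1J\sum_{j=1}^Jb_{2^jR_0}$. The supports of the matrices $G_{2^jR_0}$ have bounded overlap, so their average is $O(1/J)$ in $W^{1,\infty}$. It is therefore $O(1/J)$ as an operator on $H^\varsigma$. The average of the errors $(2^jR_0)^{1-a}$ is $O(1/J)$ as well. Finally, $\dv b\geq d\,1_{|x|\leq R_0}-C/J$, and $\norm{u}_{p+1}\les1$. Hence
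\[\iint_{|x-y|\leq R_0}|u(x)|^{p+1}|u(y)|^2\les M'+C/J.\]
Integrating in time and using $|M|\les2^JR_0$, we obtain \eqref{eq:mor}.
\end{proof}

Next we turn this into decay. In the following lemma $N\geq1$, and $P_1$ stands for $P_{\leq1}$.

\begin{lem}\label{lem:dec}
For every dyadic $L\geq1$, $\norm{P_{\leq L}u(t)}_\infty\to0$ as $t\to\infty$.
\end{lem}
\begin{proof}
Let $\sigma>1$ be close to $1$. Define $r$ by $\sigma=d(\frac12-\frac1r)$, which is possible since $d\geq3$. Put
\[\beta=2\sigma-a+(\sigma-1),\qquad\norm{f}_Z=\sup_{N\geq1}N^{-\beta}\norm{P_Nf}_r,\qquad Z(t)=\norm{u(t)}_Z.\]
Bernstein's inequality gives
\begin{align}\label{eq:bern}
\norm{P_Nf}_r\les N^{\sigma-a/2}\norm{f}_{H^{a/2}},\qquad\text{and}\quad\sigma-\tfrac a2<\beta.
\end{align}
So $Z$ is bounded and continuous. It suffices to show that $Z(t)\to0$.

{\bf Step 1:} $\frac1T\int_0^TZ\,dt\to0$ as $T\to\infty$.

Suppose $Z(t)\geq\delta$. By \eqref{eq:bern} there is $N\les_\delta1$ with $\norm{P_Nu(t)}_r\ges_\delta1$. Since the mass is bounded, $\norm{P_Nu(t)}_\infty\ges_\delta1$. Hence, on some ball of radius $R(\delta)$, the integral of $|u(t)|^2$ is $\ges_\delta1$. By H\"older's inequality the same is true for $|u(t)|^{p+1}$. Lemma \ref{lem:mor} now shows that the set of such $t$ has density zero.

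{\bf Step 2:} $\norm{F(u(t))}_{r'}\les Z(t)^{1+\gamma}$ for some $\gamma>0$.

Let $\rho=pr'$ and define $\theta$ by $d(\frac12-\frac1\rho)=\theta\sigma$. At $\sigma=1$ we have $p\theta=\frac{d(p-1)}2-1$. So \eqref{eq:prange} gives $\frac1p<\theta<1$ for $\sigma$ near $1$. Let $\frac1p<\theta_0<\theta$. We interpolate $L^\rho$ between $L^2$ and $L^r$, and bound the $L^r$ norm by a geometric mean of $N^\beta Z$ and \eqref{eq:bern}. This yields
\[\norm{P_Nu}_\rho\les Z^{\theta_0}N^{\theta_0(\beta-\sigma+\frac a2)+\sigma\theta-\frac a2}.\]
At $\sigma=1$ and $\theta_0=\frac1p$, the exponent of $N$ equals $\frac1{2p}\{d(p-1)-a(p+1)\}$, which is negative by \eqref{eq:prange}. Fix $\sigma$ and $\theta_0$ close to these values and sum over $N$. The claim follows with $1+\gamma=p\theta_0$.

{\bf Step 3:} conclusion.

The dispersive estimate gives $\norm{S(t)P_N}_{L^{r'}\to L^r}\les N^{2\sigma}\jb{N^at}^{-\sigma}$. For $P_{\leq1}$ this follows by summing over the low frequencies, as $a<2$. By the choice of $\beta$, Duhamel's formula and Step 2 imply
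\begin{align}\label{eq:volt}
Z(t)\leq\norm{S(t)\phi}_Z+\int_0^tk(t-\tau)Z(\tau)^{1+\gamma}d\tau,
\end{align}
where $k(t)=C\min\{t^{-1+(\sigma-1)/a},t^{-\sigma}\}$ is integrable on $(0,\infty)$. Also $\norm{S(t)\phi}_Z\to0$, by \eqref{eq:bern} and density.

Let $\delta>0$ satisfy $\norm{k}_1\delta^\gamma\leq\frac14$. Choose $\ell$ with $\norm{Z}_\infty^{1+\gamma}\int_\ell^\infty k\leq\delta/5$. By Step 1 there are arbitrarily large $t_0$ for which $\int_{t_0-\ell}^{t_0}Z$ is as small as we like. Since $Z$ is bounded and $k\in L^1$, we can thus choose $t_0$ so that, for all $t\geq t_0$,
\[\norm{S(t)\phi}_Z\leq\frac\delta5,\qquad\int_{t_0-\ell}^{t_0}k(t-\tau)Z(\tau)^{1+\gamma}d\tau\leq\frac\delta5.\]
Then \eqref{eq:volt} becomes
\[Z(t)\leq\frac{3\delta}5+\int_{t_0}^tk(t-\tau)Z(\tau)^{1+\gamma}d\tau,\quad t\geq t_0.\]
By continuity $Z(t)\leq\delta$ for all $t\geq t_0$. Since $\delta$ is arbitrarily small, the lemma follows.
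\end{proof}

\begin{proof}[Proof of Theorem \ref{thm3}]
Let $Y(I)=\norm{u}_{X^{a/2}(I)}$. By the local theory there are $\tau_0,C_1>0$ such that $Y(I)\leq C_1$ whenever $|I|\leq\tau_0$. Suppose that $I=[T,T']$ and $K_I(|u|^{p-1})\leq\e_0$. Then \eqref{eq:con} shows that $u\in\cB(u(T))$ on $I$. By \eqref{eq:Xs},
\begin{align}\label{eq:boot}
K_I(|u|^{p-1})\leq\e_0\ \Longrightarrow\ Y(I)\leq C_2,
\end{align}
where $C_2\geq C_1$ is independent of $I$.

Choose $m$ with $\max\{\frac4d,4-2a\}<m<p-1$. Then $0<s(m)<s_c<\frac a2$. We apply Proposition \ref{prop:w} to $P_{\leq L}u$ with the exponent $m$, and to $u_{>L}$ with the exponent $p-1$. This gives
\[K_I(|u|^{p-1})\les\norm{P_{\leq L}u}_{L^\infty(I\times\R^d)}^{p-1-m}Y(I)^m+\big(L^{s_c-a/2}Y(I)\big)^{p-1}.\]
Take $L$ large, and then $T$ large according to Lemma \ref{lem:dec}. For every $I=[T,T']$ we then have
\[Y(I)\leq10C_2\ \Longrightarrow\ K_I(|u|^{p-1})\leq\e_0.\]
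If $Y([T,T'])\leq C_2$, then $Y([T,T'+\tau_0])\leq10C_2$, and \eqref{eq:boot} improves this to $C_2$. By induction $Y([T,\infty))\leq C_2$. So $S(-t)u(t)$ has finite $2$-variation in $H^{a/2}$ on $[T,\infty)$, and it converges as $t\to\infty$.
\end{proof}

\appendix

\section{Conservation of mass and energy}

Assume that $s=a/2$ satisfies \eqref{eq:cond}. Let $u\in\cB(\phi)$ be the solution on the interval $I$ constructed in Section 3. Write $P=P_{\leq L}$ and consider
\[i\partial_tu^L=D^au^L+PF(Pu^L),\quad u^L(0)=\phi.\]
The operator $P$ has norm at most $1$ on $X$ and maps $\cB(\phi)$ into itself. So the same contraction argument gives a solution $u^L\in\cB(\phi)$ on $I$. The nonlinear term has bounded frequency support, and a direct differentiation shows that
\[\norm{u^L}_2^2\quad\text{and}\quad\frac12\norm{D^{a/2}u^L}_2^2+\frac\mu{p+1}\norm{Pu^L}_{p+1}^{p+1}\]
are constant in time. By \eqref{eq:con},
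\[\norm{u^L-u}_X\leq\tfrac14\norm{u^L-u}_X+\tfrac14\norm{(1-P)u}_X+\norm{(1-P)\cD F(u)}_X.\]
Hence $u^L\to u$ in $X$ as $L\to\infty$. By \eqref{eq:env} the convergence holds in $C(I;H^{a/2})$. Since $H^{a/2}\subset L^{p+1}$, the mass and the energy of $u$ are conserved.

\end{document}
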